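\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[mathscr]{eucal}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{KLem}[equation]{Key Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{MainThm}[equation]{Main Theorem}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Remind}[equation]{Reminder}
\newtheorem{Cons}[equation]{Construction}

\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
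\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spech}{Spec^h}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\val}{val}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\Nyg}{\mathcal{N}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Ac}{A_{\cris}}
\newcommand{\ideal}[1]{\langle #1\rangle}

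\begin{document}

\title{The spectrum of prismatic $F$-gauges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify perfect prismatic $F$-gauges up to the tensor-triangular structure. For a smooth variety in characteristic~$p$, or a smooth formal scheme over a $p$-adic ring of integers, the Balmer spectrum consists of two copies of the special fibre, one for Hodge and one for de Rham cohomology, together with one or two further points per connected component. Over the integers~$\cO_C$ of a complete algebraically closed field, the spectrum has seven points and there are fourteen thick tensor ideals. Over $\cO_C/p$, it is the Fargues--Fontaine curve with three points added. We also prove a nilpotence theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the tensor-triangular geometry of $p$-adic cohomology. We first state our result for smooth formal schemes, and then two results over non-noetherian bases, where new points appear.

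\subsection*{Smooth formal schemes}

Fix a prime~$p$. To a bounded $p$-adic formal scheme~$X$, Drinfeld~\cite{Dri} and Bhatt--Lurie~\cite{Bha} attach a stack~$X^\Syn$. Its perfect complexes are the \emph{perfect prismatic $F$-gauges}. They are the coefficients for integral $p$-adic cohomology, and they generalize the gauges of Fontaine--Jannsen~\cite{FJ}. They form a rigid tensor-triangulated category (\emph{tt-category})
\[
\cK(X)=\Perf(X^\Syn).
\]
When can one $F$-gauge be built from another by cones, summands and tensoring? Answering this amounts to computing the spectrum $\Spc(\cK(X))$ of~\cite{Bal05}. To our knowledge the problem has remained open, even for $X=\Spf(\bbZ_p)$.

Some points of the spectrum are easy to name. An $F$-gauge has Hodge, de Rham, crystalline and \'etale realizations (Definition~\ref{Def:real}), and the kernel of each is a prime. One has to decide which of these primes coincide and whether there are others.

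Let $k$ be a perfect field of characteristic~$p$, and let $K$ be a finite totally ramified extension of~$W(k)[1/p]$.

\begin{MainThm}[Theorem~\ref{Thm:smooth}]
Let $X$ be a connected, separated, quasi-compact $p$-adic formal scheme, smooth over~$\cO_K$, with special fibre~$X_0$. Then
\[
\Spc(\cK(X))=X_0^{\Hod}\ \sqcup\ X_0^{\dR}\ \sqcup\ \{\et_p\}\ \sqcup\ \{\cris\},
\]
where $X_0^\Hod$ and $X_0^\dR$ are copies of~$X_0$. The closed subsets are the whole space, the complement of~$\{\cris\}$, and the sets $Z'^{\,\Hod}\sqcup Z^\dR$ for closed $Z\subseteq Z'\subseteq X_0$. If $X$ is smooth over~$k$ instead, the same holds with the point~$\et_p$ removed.
\end{MainThm}

For instance, $\Spc(\cK(\Spf\cO_K))$ is a chain of four points. In general, we get the list of all \emph{tt-ideals}, that is, of all thick tensor ideals.

\begin{Cor}\label{Cor:ideals}
For $X$ as above, the tt-ideals of $\cK(X)$ are $\cK(X)$ itself, the ideal $\ideal{\cone(p)}$, and one ideal for each pair $V\subseteq V'$ of specialization-closed subsets of~$X_0$. These are all distinct, except that $\ideal{\cone(p)}$ is the ideal of the pair $(X_0,X_0)$ when $X$ is smooth over~$k$.
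\end{Cor}

\subsection*{A geometric point}

Let $C$ be a complete algebraically closed extension of~$\bbQ_p$. Over~$\cO_K$, all realizations with values in characteristic zero have the same kernel. Over~$\cO_C$, they have four different kernels.

\begin{Thm}[Theorem~\ref{Thm:OC}]
The spectrum of $\cK(\Spf\cO_C)$ is the seven-point space
\begin{equation}\label{eq:seven}
\vcenter{\xymatrix@R=.5em@C=1.5em{
& \Hod_p \\
\dR_p \ar@{-}[ru] && \Hod_0 \ar@{-}[lu] \\
\et_p \ar@{-}[u] & \cris \ar@{-}[lu] \\
&& \dR_0 \ar@{-}[lu] \ar@{-}[uu] \\
& \et_0 \ar@{-}[luu] \ar@{-}[ru]
}}
\end{equation}
where specialization goes upwards. There are exactly fourteen tt-ideals.
\end{Thm}

Four objects account for this picture. The cone of~$p$ is supported on the closure of~$\et_p$, and the cone of the Bott element on the closure of~$\dR_0$. The structure sheaf of the Hodge locus is supported on the closure of~$\Hod_0$. The fourth is a Koszul complex whose rational crystalline realization is non-zero, although its rational de Rham and Hodge realizations vanish. See Construction~\ref{Cons:four}.

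\subsection*{The Fargues--Fontaine curve}

Let $P=\bigoplus_{d\ge0}(B^+_\cris)^{\varphi=p^d}$, so that $\Proj(P)$ is the curve of~\cite{FF}.

\begin{Thm}[Theorem~\ref{Thm:FF}]
The spectrum of $\cK(\Spec\cO_C/p)$ contains $\Proj(P)$ as an open subspace. The complement is a chain of three points $\cris\leadsto\dR_p\leadsto\Hod_p$, and every point of the curve specializes to~$\cris$.
\end{Thm}

\subsection*{Relation with earlier work}

Spectra are known for various categories of Tate and Artin motives~\cite{Gal19,BG25,SS}, for filtered modules~\cite{Gal18}, and for large classes of algebraic stacks~\cite{Hall,Lau}. The results on stacks do not apply here because $X^\Syn$ is formal. Its field-valued points only see the primes in $X_0^\Hod\sqcup X_0^\dR$. The remaining primes come from invariant ideals in complete rings. In this respect the problem resembles the Hovey--Strickland conjecture on dualizable $K(n)$-local spectra, for which see~\cite{Ma}.

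Several ingredients have precedents in $p$-adic Hodge theory. The specializations $\et_p\leadsto\dR_p\leadsto\Hod_p$ express the semicontinuity found by Bhatt--Morrow--Scholze~\cite{BMS}. Coherent $F$-gauges up to isogeny, and their \'etale realization, were studied by Bhatt--Lurie over~$\bbZ_p$ \cite[Ch.\,6]{Bha} and by Pentland~\cite{Pen} over smooth bases. Section~\ref{sec:ranks} overlaps with that work; we give direct proofs of what we need. Part~\ref{part:I} relies on the classification of $\varphi$-modules in~\cite{FF}. We do not treat singular noetherian schemes or general perfectoid rings.

\subsection*{Proof outline}

Evaluating an $F$-gauge on a prism gives a graded complex over a Rees algebra. We show that finitely many evaluations detect $\otimes$-nilpotence of morphisms (Lemma~\ref{Lem:square} and Key Lemma~\ref{KLem:nil}). Hence every prime of~$\cK(X)$ comes from a prime of a Rees algebra. The Frobenius structure makes the jump ideals of the complex nearly Frobenius-invariant, so we classify such ideals up to radical. Over~$\cO_C$ this is the heart of the matter, and the tool is Key Lemma~\ref{KLem:Lang}. Finally, we construct an $F$-gauge for each support that has not been excluded.

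\section{Background and notation}

\begin{Remind}\label{Rmd:Spc}
Let $\cK$ be an essentially small rigid tt-category. Its spectrum $\Spc(\cK)$ is the set of prime tt-ideals. The supports $\supp(F)=\{\mathscr P\mid F\notin\mathscr P\}$ form a basis of closed sets. If $\Spc(\cK)$ is noetherian, tt-ideals correspond bijectively to specialization-closed subsets~\cite{Bal05}.

A tt-functor $M\colon\cK\to\mathscr L$ \emph{detects nilpotence} if $M(f)=0$ implies $f^{\otimes n}=0$ for some~$n$. In that case $\Spc(M)$ is surjective \cite[Thm.\,1.3]{Bal18}. For a commutative ring~$S$ we have $\Spc(\Perf(S))=\Spec(S)$, and a morphism of $\Perf(S)$ that vanishes over every residue field is $\otimes$-nilpotent~\cite{Tho}.
\end{Remind}

Given a tt-functor $M\colon\cK\to\Perf(S)$ and $\fq\in\Spec(S)$, the \emph{rank function} at~$\fq$ is
\[
\rk_\fq(F)=\dim H^*(M(F)\otimes_S\kappa(\fq)).
\]
It is upper semicontinuous in~$\fq$. Its kernel $\{F\mid\rk_\fq(F)=0\}$ is a prime of~$\cK$.

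\begin{Lem}\label{Lem:ranks}
Suppose that $M$ detects nilpotence. Let $\Sigma\subseteq\Spec(S)$ be such that every rank function equals $\rk_\fq$ for some $\fq\in\Sigma$. Then every prime of~$\cK$ is the kernel of some $\rk_\fq$ with $\fq\in\Sigma$. Moreover, a morphism~$f$ is $\otimes$-nilpotent if and only if $M(f)\otimes\kappa(\fq)=0$ for all $\fq\in\Sigma$.
\end{Lem}

\begin{proof}
A morphism $f\colon F\to G$ vanishes over $\kappa(\fq)$ if and only if $\rk_\fq(\cone f)=\rk_\fq(F)+\rk_\fq(G)$. Now apply Reminder~\ref{Rmd:Spc}.
\end{proof}

\begin{Remind}\label{Rmd:jump}
Let $N$ be a bounded complex of finite free $S$-modules. Its \emph{jump ideal} $I_{i,j}(N)$ is generated by the minors of size $\rk(N^i)-j+1$ of $d^{i-1}\oplus d^i$; see~\cite{BW}. It cuts out the primes where $\dim H^i(N\otimes\kappa(\fq))\ge j$. Over a local ring, two quasi-isomorphic such complexes differ by contractible summands, which do not affect~$I_{i,j}$. So jump ideals are defined for every perfect complex. They are finitely generated and commute with arbitrary base change.
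\end{Remind}

\begin{Remind}\label{Rmd:gauges}
We use the following facts from \cite[Ch.\,5, \S6.1]{Bha}; see also \cite{GL,GM}.
\begin{enumerate}[\rm(a)]
\item The prismatization $X^\Delta$ has two open immersions $j_\HT,j_\dR$, with disjoint images, into the filtered prismatization~$X^\Nyg$. An object of $\cK(X)$ is a perfect complex~$F$ on~$X^\Nyg$ with an isomorphism $j_\HT^*F\simeq j_\dR^*F$. More precisely, $\cK(X)$ is the homotopy category of the equalizer of $j_\HT^*$ and~$j_\dR^*$. These constructions are functorial and Zariski-local in~$X$.

\item Let $(A,(E))$ be a bounded prism with a map $\Spf(A/E)\to X$, and let
\[
B=A[u,t]/(ut-E)
\]
be the Rees algebra of~$(E)$, with $\deg u=1=-\deg t$. There is a map
\[
\rho_A\colon\Spf(B)/\Gm\to X^\Nyg,
\]
natural in the prism; the source is $(p,E)$-adically completed. The preimages of $j_\HT$ and $j_\dR$ are $\{u\ne0\}$ and $\{t\ne0\}$, both isomorphic to $\Spf(A)$. On the first, $\rho_A$ is the tautological map to~$X^\Delta$. On the second, it is that map precomposed with~$\varphi$.

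Thus $F\in\cK(X)$ gives a perfect complex of graded $B$-modules $M=M_A(F)$, and a perfect $A$-complex $N=M[1/u]_0$ with $M[1/t]_0\simeq\varphi^*N$. In particular
\begin{equation}\label{eq:phi}
\varphi^*N[1/E]\simeq N[1/E].
\end{equation}

\item If the prism is perfect and $X=\Spf(A/E)$, then $\rho_A$ is an isomorphism. An $F$-gauge is then exactly a pair $(M,\ \varphi^*(M[1/u]_0)\simeq M[1/t]_0)$.

\item There is a map $X\times B\Gm\to X^\Nyg$, natural in~$X$. In the situation of~(c) it is the inclusion of $\{u=t=0\}$.
\end{enumerate}
\end{Remind}

\begin{Rem}\label{Rem:types}
In the situation of~(b), let $\fp\in\Spec(A)$ and $\fr\in\Spec(A/E)=V(u,t)$, and put
\[
n_\fp(F)=\dim H^*(N\otimes_A\kappa(\fp)),\qquad h_\fr(F)=\dim H^*(M\otimes_B\kappa(\fr)).
\]
Every rank function of $M_A\colon\cK(X)\to\Perf(B)$ is of one of these two types. Indeed, let $\fq\in\Spec(B)$ lie over $\fp\in\Spec(A)$. Then $\rk_\fq=n_\fp$ if $u\notin\fq$, and $\rk_\fq=n_{\varphi^{-1}(\fp)}$ if $t\notin\fq$. Semicontinuity along the two axes gives
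\begin{equation}\label{eq:axes}
h_{\fp/E}\ \ge\ n_\fp\qquad\text{and}\qquad h_{\fp/E}\ \ge\ n_{\varphi^{-1}(\fp)}\qquad\text{if }E\in\fp.
\end{equation}
Call an ideal $I\subseteq A$ \emph{stable} if it is finitely generated and $\varphi(I)A[1/E]=IA[1/E]$. By~\eqref{eq:phi}, all jump ideals of~$N$ are stable.
\end{Rem}

\begin{Def}\label{Def:real}
A map $\Spec(\kappa)\to X$ from a perfect field gives the prism $(W(\kappa),(p))$. The \emph{Hodge}, \emph{de Rham} and \emph{crystalline realizations} at this point are $M\otimes_B\kappa$ (with $u=t=0$), $\varphi^*N\otimes\kappa$, and $\varphi^*N[1/p]$.

A map $\Spf(\cO_C)\to X$ gives the prism $(W(\cO_{C^\flat}),\ker\theta)$. The \emph{\'etale realizations} modulo~$p$ and in characteristic zero are $N\otimes C^\flat$ and $N\otimes W(C^\flat)[1/p]$; these are the usual ones up to extension of scalars. The Hodge and de Rham realizations in characteristic zero are $M\otimes_BC$ and $\varphi^*N\otimes C$.
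\end{Def}

\part{Geometric points}\label{part:I}

\section{Stable ideals of \texorpdfstring{$A_{\inf}$}{Ainf}}

\begin{Not}\label{Not:Ainf}
Throughout Part~\ref{part:I}, let $A=W(\cO_{C^\flat})$. Let $\fm$ be the maximal ideal of~$\cO_{C^\flat}$ and $k$ its residue field. Choose $\varpi\in\fm$ with $\cO_{C^\flat}/\varpi=\cO_C/p$. Let $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ and put
\[
\nu=[\epsilon^{1/p}]-1,\qquad \xi=\varphi(\nu)/\nu,\qquad \fq_n=(\varphi^{-n}\xi)\quad(n\ge0).
\]
We take $E=\xi$, which generates $\ker\theta$. The $\fq_n$ are distinct principal primes, and $\bigcap_{n\ge1}\fq_n=(\nu)$ by \cite[Lem.\,3.23]{BMS}. The prime $W(\fm)=\ker(A\to W(k))$ contains~$\nu$. Let $[\fm]A$ be the ideal generated by the Teichm\"uller lifts of elements of~$\fm$. The ring $A/[\fm]A$ has no $p$-torsion, and we set
\[
\Lambda=(A/[\fm]A)[1/p].
\]
\end{Not}

\begin{Remind}\label{Rmd:FF}
The ring $\Lambda$ is denoted $\overline B$ in~\cite{FF}. It is a local domain, and its maximal ideal is the image of~$W(\fm)$ \cite[\S1.10]{FF}. In particular $\xi\in\Lambda^\times$. The Dieudonn\'e--Manin classification holds over~$\Lambda$: every finite free $\Lambda$-module with a bijective $\varphi$-linear endomorphism has a basis on which some power $\varphi^h$ acts diagonally, by integer powers of~$p$ \cite[\S11.1]{FF}.
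\end{Remind}

\begin{Lem}\label{Lem:eigen}
Let $J\subsetneq\Lambda$ be a finitely generated ideal with $\varphi(J)=J$. Up to radical, $J$ is generated by finitely many elements~$v$, each satisfying $\varphi(v)=p^dv$ for some $d\ge1$.
\end{Lem}

\begin{proof}
Write a minimal generating set of~$J$ as a column vector~$\mathbf v$. Then $\varphi(\mathbf v)$ is another minimal generating set, so $\varphi(\mathbf v)=D\mathbf v$ with $D$ invertible. By Reminder~\ref{Rmd:FF} we may change basis so that each generator~$f$ satisfies $\varphi^h(f)=p^ef$ for some $e\in\bbZ$.

For such an~$f$, the elements $g_i=p^{-ei}\varphi^i(f^h)\in J$ depend only on $i$ modulo~$h$, and $\varphi(g_i)=p^eg_{i+1}$. Their elementary symmetric functions lie in~$J$ and are eigenvectors of~$\varphi$, with eigenvalues powers of~$p$. They generate an ideal containing $g_0^h=f^{h^2}$.

It remains to show that $d\ge1$ if $v$ is a non-zero non-unit with $\varphi(v)=p^dv$. After scaling, $v$ lifts to $a=\sum[a_i]p^i\in W(\fm)$. Put $f_a(n)=\min_{i\le n}\val(a_i)$. This function is positive and non-increasing, and it tends to~$0$ because $a\notin[\fm]A$. We have $f_a(n)\ge\val(c)$ if and only if $a\in[c]A+p^{n+1}A$. Hence $f_a(n)$ depends, for $n\gg0$, only on $a$ modulo~$[\fm]A$. If $d\le0$, then $a\equiv p^{-d}\varphi(a)$ gives $f_a(n)=pf_a(n+d)\ge pf_a(n)$ for $n\gg0$, which is absurd.
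\end{proof}

The next statement produces elements in a finitely generated ideal by solving Frobenius equations. The integrality step is in the spirit of \cite[Lem.\,4.26]{BMS}.

\begin{KLem}\label{KLem:Lang}
Let $L=W(C^\flat)$. Let $D$ be an $r\times r$ matrix over~$A$, and let $w\in L^r$ satisfy $\varphi(w)=Dw$.
\begin{enumerate}[\rm(a)]
\item We have $w\in A^r$.
\item Let $I\subseteq A$ be a non-zero finitely generated ideal such that $dI\subseteq\varphi(I)$ for every entry~$d$ of~$D$. Then all coordinates of~$w$ lie in $I[1/p]$.
\end{enumerate}
\end{KLem}

\begin{proof}
(a) Fix~$m$, and choose $0\ne c\in\fm$ with $[c]w\in A^r+p^mL^r$. Then $[c^{1/p}]w=\varphi^{-1}(D[c]w)$ also lies in $A^r+p^mL^r$. By iteration, the first $m$ Teichm\"uller coefficients of each coordinate have valuation at least $-\val(c)/p^j$ for all~$j$. So they are integral.

(b) The $\varphi^{-1}$-linear map $\psi(z)=\varphi^{-1}(Dz)$ preserves~$I^{\oplus r}$ and fixes~$w$. Choose a surjection $\pi\colon A^n\to I^{\oplus r}$ and a $\varphi^{-1}$-linear endomorphism $\Psi$ of~$A^n$ with $\pi\Psi=\psi\pi$. Extend scalars to the discrete valuation ring~$L$. The image of $\pi\colon L^n\to L^r$ is $p^aL^r$, where $IL=p^aL$. Its kernel~$T$ is finite free and $\Psi$-stable.

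We claim that $1-\Psi$ is surjective on~$T$. By completeness it suffices to check this modulo~$p$. Since $C^\flat$ is algebraically closed, $T/p$ is the sum of a subspace on which $\Psi$ is nilpotent and a subspace with a basis of fixed vectors. The map $1-\Psi$ is surjective on both.

Hence $p^aw=\pi(v)$ for some $v\in L^n$ with $\Psi(v)=v$. The latter equation has the form $\varphi(v)=D'v$ with $D'$ a matrix over~$A$. By~(a) we get $v\in A^n$, so $p^aw\in I^{\oplus r}$.
\end{proof}

\begin{Prop}\label{Prop:stable}
Let $I\subseteq A$ be a stable ideal and let $\fp\supseteq I$ be a prime with $p\notin\fp$.
\begin{enumerate}[\rm(a)]
\item If $I\ne0$ then $\nu\in\fp$.
\item If $I\subseteq\fq_1$ then $I\subseteq(\nu)$.
\item If $I\not\subseteq\fq_1$ then $\fp\subseteq W(\fm)$, and $\fp$ contains every stable ideal $I'\subseteq W(\fm)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose $c\ge1$ with $\xi^cI\subseteq\varphi(I)$ and $\xi^c\varphi(I)\subseteq I$. For~(a), apply Key Lemma~\ref{KLem:Lang} to the equation $\varphi(\nu^c)=\xi^c\nu^c$.

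For~(b), suppose that $I\subseteq\fq_n$ with $n\ge1$. As $\xi\notin\fq_n$ we get $\varphi(I)\subseteq\fq_n$, that is, $I\subseteq\fq_{n+1}$. So $I\subseteq\bigcap_{n\ge1}\fq_n=(\nu)$.

In case~(c), the image of $\varphi(I)$ in $A/\xi=\cO_C$ is non-zero. Hence $\varphi(I)+(\xi^c)$ contains a power of~$p$. The ideal $\mathfrak c=\{d\in A\mid dI\subseteq\varphi(I)\}$ contains $\varphi(I)+(\xi^c)$. So it contains $p^m$ and $[\varpi]^m$ for some $m\ge1$. Key Lemma~\ref{KLem:Lang}, applied to $w=[\varpi]^m$, gives $[\varpi]\in\fp$. Thus $\fp$ corresponds to a prime of~$\Lambda$, and $\fp\subseteq W(\fm)$.

Now $I'\Lambda$ is a proper ideal, finitely generated and $\varphi$-invariant. By Lemma~\ref{Lem:eigen} it suffices to show that $\fp\Lambda$ contains every $v$ with $\varphi(v)=p^dv$ and $d\ge1$. We are free to replace $v$ by a power and to multiply it by a power of~$p$. So we may assume that $d\ge m$ and that $v$ lifts to $a\in A$. Then $\varphi(a)=p^da+[b]a'$ with $b\in\fm$ and $a'\in A$. Replacing $a$ by $\varphi^j(a)$ for large~$j$, we may also assume that $\varpi^{2m}$ divides~$b$. Then
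\[
\varphi\begin{pmatrix}a\\ [\varpi]^m\end{pmatrix}=
\begin{pmatrix}p^d&[b/\varpi^m]\,a'\\0&[\varpi]^{m(p-1)}\end{pmatrix}
\begin{pmatrix}a\\ [\varpi]^m\end{pmatrix},
\]
and the matrix has entries in~$\mathfrak c$. Key Lemma~\ref{KLem:Lang} gives $a\in I[1/p]$, so $a\in\fp$.
\end{proof}

\begin{Exa}\label{Exa:w}
Since $\xi\in L^\times$ and $C^\flat$ is algebraically closed, there is $w\in L^\times$ with $\varphi^2(w)=\xi w$. Key Lemma~\ref{KLem:Lang}\,(a), applied to the vector $(w,\varphi w)$, shows that $w\in A$. Its image in $W(k)$ satisfies $\varphi^2(w)=pw$, so $w\in W(\fm)$. Modulo~$p$ we have
\[
\val(\varphi w)=\tfrac{p}{p^2-1}\val(\xi)<\val(\xi),
\]
so $\xi$ does not divide~$\varphi(w)$. Therefore $I_w=(w,\varphi w)$ is a stable ideal that is contained in $W(\fm)$ but not in~$\fq_1$.
\end{Exa}

\begin{Cor}\label{Cor:four}
The zero locus in $\Spec(A[1/p])$ of a stable ideal is one of the sets
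\[
\varnothing\ \subset\ V(I_w)\ \subset\ V(\nu)\ \subset\ \Spec(A[1/p]).
\]
The three successive differences contain $W(\fm)$, $\fq_1$ and $(0)$ respectively.
\end{Cor}

\begin{proof}
Let $I\ne0$ be stable, and use Proposition~\ref{Prop:stable}. If $I\subseteq\fq_1$ then $V(I)=V(\nu)$ by (a) and~(b). Otherwise, by~(c), either $V(I)$ is empty or $I\subseteq W(\fm)$. In the second case (c) applies to both pairs $(I,I_w)$ and $(I_w,I)$, so $V(I)=V(I_w)$. The inclusion $V(I_w)\subseteq V(\nu)$ follows from~(a).
\end{proof}

\section{Spectrum over \texorpdfstring{$\cO_C$}{OC}}

Let $\cK=\cK(\Spf\cO_C)$ and $B=A[u,t]/(ut-\xi)$.

\begin{Lem}\label{Lem:square}
If a morphism $f$ of~$\cK$ vanishes in $\Perf(B)$, then $f^{\otimes2}=0$.
\end{Lem}

\begin{proof}
Forgetting the grading is faithful. By Reminder~\ref{Rmd:gauges}\,(a) and~(c), there is an exact sequence, natural in $F,G\in\cK$,
\[
\Hom_A(j_\HT^*F,\,j_\dR^*G[-1])\xrightarrow{\ \partial\ }\Hom_\cK(F,G)\longrightarrow\Hom_B(M(F),M(G)).
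\]
Let $g$ and $g'$ be composable morphisms with $M(g)=0$ and $M(g')=0$. Writing $g=\partial(h)$, we get $g'g=\partial(j_\dR^*(g')h)=0$. Apply this to $f^{\otimes2}=(f\otimes1)(1\otimes f)$.
\end{proof}

\begin{Not}
We name seven primes of~$\cK$ as kernels of rank functions, in accordance with Definition~\ref{Def:real}:
\[
\begin{array}{c|c|c|c|c|c|c}
\et_0&\et_p&\dR_0&\cris&\dR_p&\Hod_0&\Hod_p\\ \hline
n_{(0)}&n_{(p)}&n_{\fq_1}&n_{W(\fm)}&n_{(p)+W(\fm)}&h_{(0)}&h_{\fm_C}
\end{array}
\]
\end{Not}

\begin{Prop}\label{Prop:seven}
Every rank function of $M\colon\cK\to\Perf(B)$ is one of these seven. Hence $\cK$ has no other primes.
\end{Prop}

\begin{proof}
The rings $A/p$ and $A/\xi$ have two primes each. By Corollary~\ref{Cor:four}, applied to the jump ideals of~$N$, the function $\fp\mapsto n_\fp(F)$ is constant on each of the three strata of $\Spec(A[1/p])$. Conclude by Remark~\ref{Rem:types} and Lemmas~\ref{Lem:square} and~\ref{Lem:ranks}.
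\end{proof}

\begin{Cons}\label{Cons:four}
We exhibit four objects of~$\cK$ and their supports.
\begin{enumerate}[\rm(a)]
\item Clearly $\supp(\cone(p))=\{\et_p,\dR_p,\Hod_p\}$.

\item The sequence $(t,u)$ is regular, so $\mathbb H=B/(u,t)$ is perfect. It vanishes after inverting $u$ or~$t$, so it is an $F$-gauge. Its support is $\{\Hod_0,\Hod_p\}$.

\item Let $\mathbb L=Be$ with $\deg e=-1$, glued by $\varphi^*(ue)\mapsto t^{-1}e$. The section $\beta=\nu\cdot ue=\varphi(\nu)\cdot t^{-1}e$ respects the gluing. This is the Bott element $\beta\colon\unit\to\mathbb L$. Its cone is supported where $\nu u$ vanishes:
\[
\supp(\cone(\beta))=\{\dR_0,\cris,\dR_p,\Hod_0,\Hod_p\}.
\]

\item Let $\mathbb V=Be_1\oplus Be_2$ with $\deg e_1=0$ and $\deg e_2=-1$, glued by $\varphi^*(e_1)\mapsto t^{-1}e_2$ and $\varphi^*(ue_2)\mapsto e_1$. With $w$ as in Example~\ref{Exa:w}, the section
\[
\sigma=\varphi(w)\,e_1+w\cdot ue_2=\varphi(w)\,e_1+\varphi^2(w)\cdot t^{-1}e_2
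\]
respects the gluing. The complex $\Kos(\sigma)=(\unit\to\mathbb V\to\bigwedge^2\mathbb V)$ is supported where $\varphi(w)$ and $wu$ both vanish. On $\{u\ne0\}$ this locus is $V(I_w)$, and on $\{u=t=0\}$ it is cut out by $\theta(\varphi w)\ne0$. As $w\notin pA$, Example~\ref{Exa:w} gives
\[
\supp(\Kos(\sigma))=\{\cris,\dR_p,\Hod_p\}.
\]
\end{enumerate}
\end{Cons}

\begin{Thm}\label{Thm:OC}
The spectrum of $\cK(\Spf\cO_C)$ is the space~\eqref{eq:seven}. It has fourteen closed subsets, so there are fourteen tt-ideals.
\end{Thm}

\begin{proof}
Proposition~\ref{Prop:seven} gives the points. Every support is closed upwards in~\eqref{eq:seven}. Indeed, the relation $\dR_0\leadsto\cris$ follows from Corollary~\ref{Cor:four}, and the others follow from semicontinuity and~\eqref{eq:axes}.

Conversely, for each point, the set consisting of that point and all points above it is a support. The seven objects are $\unit$, the four objects of Construction~\ref{Cons:four}, $\cone(p)\otimes\cone(\beta)$, and $\cone(p)\otimes\mathbb H$. So the points are distinct and there are no further specializations.

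Three closed subsets omit~$\dR_p$. A proper closed subset containing~$\dR_p$ may or may not contain~$\et_p$, and it meets $\{\cris,\Hod_0,\dR_0\}$ in one of five ways. With the whole space, this gives $3+10+1=14$.
\end{proof}

\section{Spectrum over \texorpdfstring{$\cO_C/p$}{OC/p}}

In this section $\cK=\cK(\Spec\cO_C/p)$.

\begin{Remind}\label{Rmd:cris}
The ring $\Ac$ is the $p$-completion of $A[\,[\varpi]^m/m!\mid m\ge1]$. The Rees algebra of its Nygaard filtration is
\[
\mathcal R=\bigoplus_{i\in\bbZ}\Nyg^it^{-i},\qquad \Nyg^i=\{a\in\Ac\mid\varphi(a)\in p^i\Ac\}.
\]
An object of~$\cK$ is a perfect complex~$M$ of graded $\mathcal R$-modules, together with an isomorphism between its base changes along the two maps $\mathcal R\to\Ac$ given by $at^{-i}\mapsto a$ and $at^{-i}\mapsto\varphi(a)/p^i$; see \cite[\S5.5, \S6.1]{Bha} and~\cite{GL}. Call this common base change~$N$.

Since $\mathcal R[1/p]=\Ac[1/p][t^{\pm1}]$, we get an isomorphism $\varphi_N\colon\varphi^*N[1/p]\simeq N[1/p]$. Moreover, $\mathrm{RHom}(\unit,F)[1/p]$ is the fibre of $\varphi_N-1$ on $N[1/p]$. The Tate twist $\unit\{d\}$ has $N=\Ac$ and $\varphi_N=p^{-d}\varphi$, so $\Hom(\unit,\unit\{d\})[1/p]=P_d$.

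By \cite[Ch.\,6]{FF}, we have $P_0=\bbQ_p$, and the homogeneous primes of~$P$ are $(0)$, the ideals $(f)$ with $0\ne f\in P_1$, and~$P_{>0}$.
\end{Remind}

The following is Dwork's trick; compare \cite[\S11.1]{FF}.

\begin{Lem}\label{Lem:Dwork}
There is a $\varphi$-equivariant surjection of $A$-algebras $\Ac[1/p]\to\Lambda$. For every $F\in\cK$, the fibres of $\varphi_N-1$ on $N[1/p]$ and on $N\otimes\Lambda$ agree. In particular $P_d\cong\Lambda^{\varphi=p^d}$.
\end{Lem}

\begin{proof}
For $j\ge0$, the ring $A/[\varpi^{1/p^j}]$ is $p$-complete and has no $p$-torsion. So it is a quotient of~$\Ac$. The kernel~$\mathfrak k_j$ is the closed $A$-span of $[\varpi^{1/p^j}]$ and of the $\gamma_m=[\varpi]^m/m!$ for $m\ge1$. The ring $\Lambda$ is the colimit of the rings $(\Ac/\mathfrak k_j)[1/p]$.

We have $\varphi^n(\gamma_m)=\frac{(p^nm)!}{m!}\gamma_{p^nm}$, and for $n\ge1$ the coefficient has $p$-adic valuation at least~$p^{n-1}$. Thus
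\[
\varphi^n(\mathfrak k_j)\subseteq p^{p^{n-j-1}}\mathfrak k_j\qquad\text{for }n>j.
\]
Represent $N$ by a finite free complex over the local ring~$\Ac$, and $\varphi_N$ by $p^{-c}$ times a semilinear chain map. Then $\sum_n\varphi_N^n$ converges on each term of $N\otimes\mathfrak k_j[1/p]$. So $\varphi_N-1$ is bijective there. Now pass to the colimit over~$j$.
\end{proof}

\begin{Thm}\label{Thm:FF}
We have $\Spc(\cK)=\Spech(P)\sqcup\{\dR_p,\Hod_p\}$. The closed subsets are $\varnothing$, $\{\Hod_p\}$, and the sets $Z\sqcup\{\dR_p,\Hod_p\}$ for closed $Z\subseteq\Spech(P)$. The points $P_{>0}$, $\dR_p$ and $\Hod_p$ are the kernels of the crystalline, de Rham and Hodge realizations at $\Spec(k)$.
\end{Thm}

\begin{proof}
The proof of Lemma~\ref{Lem:square} shows that $\cK\to\Perf(\mathcal R)$ detects nilpotence. So every point of $\supp(\cone(p))$ comes from a prime of $\mathcal R/p$.

Consider the surjection $\mathcal R\to W(k)[u,t]/(ut-p)$, and let $at^{-i}$ be in its kernel. Both $a$ and $\varphi(a)/p^i$ map to zero in~$k$. They are therefore nilpotent modulo~$p$, because $\Ac/p\to k$ has nil kernel. So $a^n\in p\,\Nyg^{in}$ for large~$n$. It follows that every prime of $\mathcal R/p$ comes from $k[u,t]/(ut)$. By Remark~\ref{Rem:types}, we get $\supp(\cone(p))=\{\dR_p,\Hod_p\}$. The pullback of~$\mathbb H$ has support~$\{\Hod_p\}$.

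The complement of $\supp(\cone(p))$ is the spectrum of $\cK[1/p]$, the category obtained by inverting~$p$ in all Hom groups \cite[\S3]{Bal10}. By Lemma~\ref{Lem:Dwork}, morphisms in $\cK[1/p]$ are computed by the fibre of $\varphi-1$ over~$\Lambda$. Hence the proof of Lemma~\ref{Lem:square} applies again, and $\cK[1/p]\to\Perf(\Lambda)$ detects nilpotence. So $\Spec(\Lambda)$ surjects onto $\Spc(\cK[1/p])$.

By Lemmas~\ref{Lem:eigen} and~\ref{Lem:Dwork}, the preimage in $\Spec(\Lambda)$ of any support is cut out by finitely many homogeneous elements of~$P$. Conversely, every such set occurs, by tensoring cones of maps $\unit\to\unit\{d\}$. Thus $\Spc(\cK[1/p])$ is homeomorphic to the image of $\Spec(\Lambda)$ in $\Spech(P)$.

This image contains $(0)$ and~$P_{>0}$, the images of the generic and the closed point. Let $0\ne f\in P_1$. If $g\in P_d$ equals $f\lambda$ with $\lambda\in\Lambda$, then $\varphi(\lambda)=p^{d-1}\lambda$ because $\Lambda$ is a domain. Here $d\ge1$ or $g=0$, as $f$ is not a unit. So $g\in fP$. Hence some prime of~$\Lambda$ contains $f$ and avoids all homogeneous elements of $P\smallsetminus fP$. Thus the image is all of $\Spech(P)$.

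Finally, a support that meets $\Spech(P)$ contains~$P_{>0}$. By semicontinuity over~$k$, we have $P_{>0}\leadsto\dR_p\leadsto\Hod_p$. This determines the closed subsets.
\end{proof}

\part{Smooth formal schemes}

\section{Charts and nilpotence}

\begin{Not}\label{Not:charts}
From now on $k$ is any perfect field of characteristic~$p$, and $W=W(k)$. Let $X$ be connected, separated, quasi-compact, and smooth over $\cO_K$ (the \emph{mixed case}) or over~$k$. Its special fibre~$X_0$ is irreducible.

We cover $X$ by finitely many \emph{charts} $\Spf(R)$. Here $R=\widetilde R\otimes_W\cO_K$ or $R=\widetilde R/p$, where $\widetilde R\ne0$ is the $p$-completion of an \'etale $W[T_1^{\pm1},\dots,T_d^{\pm1}]$-algebra. Lift Frobenius to~$\widetilde R$ by $\varphi(T_i)=T_i^p$. The chart carries a prism with $A/E=R$:
\begin{itemize}
\item in the mixed case, $A=\widetilde R[[z]]$ with $\varphi(z)=z^p$, and $E\in W[z]$ is the Eisenstein polynomial of a uniformizer~$\pi$ of~$K$;
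\item otherwise, $A=\widetilde R$ and $E=p$.
\end{itemize}
The rings $A$ and $B=A[u,t]/(ut-E)$ are regular noetherian domains, and $\varphi$ is finite flat on~$A$.

A point of the chart with values in a perfect field~$\kappa$ lifts to a map of prisms $A\to W(\kappa)$, with $z\mapsto0$. An $\cO_C$-point lifts to a map of prisms $A\to W(\cO_{C^\flat})$, with $T_i\mapsto[T_i^\flat]$ and $z\mapsto[\pi^\flat]$. So all realizations of Definition~\ref{Def:real} can be computed on charts.
\end{Not}

\begin{Remind}\label{Rmd:flat}
For a chart, $\rho_A\colon\Spf(B)/\Gm\to\Spf(R)^\Nyg$ is a faithfully flat cover; see \cite[\S5.5]{Bha}, \cite{GM} and~\cite{Pen}. By flat descent, $X^\Nyg$ has an abelian category of \emph{coherent sheaves}. It also has one of \emph{torsion sheaves}, which on charts are the graded $B$-modules in which every element is killed by a power of~$(p,E)$.

Since $B$ is regular, coherent sheaves are perfect. Thus $\cK(X)$ has a bounded t-structure for which the functors $M_A$ are t-exact and jointly faithful on the heart. The tensor product is right t-exact.
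\end{Remind}

\begin{Remind}\label{Rmd:ring}
We need three more facts, from \cite[Ch.\,2, 3 and~5]{Bha} and~\cite[\S3]{BL}. Write $\Ga^\sharp$ and $\Gm^\sharp$ for the divided power hulls of the identity. Both groups have cohomological dimension one.
\begin{enumerate}[\rm(a)]
\item Over $\bbZ_p^\Nyg$, the stack $X^\Nyg$ parametrizes the points of~$X$ with values in a ring stack~$\Ga^\Nyg$. The latter is a quotient of the Witt scheme by a flat affine group scheme. The map $\Spf(W)^\Nyg\to\bbZ_p^\Nyg$ is affine.
\item Each geometric fibre of $\Ga^\Nyg$ is either $\Ga/\Ga^\sharp$ or $\Ga\times B\Ga^\sharp$.
\item In $\bbZ_p^\Nyg$, the locus $\{t=0\}$ is $(\Ga/\Ga^\sharp)/\Gm$. Its complement is~$\bbZ_p^\Delta$, which is a formal thickening of its Hodge--Tate divisor~$B\Gm^\sharp$.
\end{enumerate}
\end{Remind}

\begin{Lem}\label{Lem:cd}
There is an integer $c$ such that $\Hom(\unit,F[i])=0$ for all $i>c$ and all $F$ in the heart of~$\cK(X)$.
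\end{Lem}

\begin{proof}
We first bound the cohomology of torsion sheaves on~$X^\Nyg$. That cohomology commutes with filtered colimits. By Mayer--Vietoris we may assume that $X$ is a chart. Then $R$ is the quotient of $W\langle y_1,\dots,y_n\rangle$ by a regular sequence. By Reminder~\ref{Rmd:ring}\,(a), the zero section of $\Ga^\Nyg$ is affine, and so is the map from $X^\Nyg$ to the $n$-fold fibre power~$(\Ga^\Nyg)^n$.

The fibres of $g\colon(\Ga^\Nyg)^n\to\bbZ_p^\Nyg$ have cohomological dimension at most~$n$, by~(b). We compute $R^ig_*$ after flat base change to a chart of~$\bbZ_p^\Nyg$, whose underlying space is the noetherian curve $\Spec\mathbb F_p[u,t]/(ut)$. A torsion sheaf localized at a generic point of this curve, or supported over its closed points, is a filtered union of finite extensions of sheaves on fibres. Any torsion sheaf maps to a sum of sheaves of the first kind, with kernel and cokernel of the second kind. Hence $R^ig_*=0$ for $i>n+1$.

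On $\bbZ_p^\Nyg$, a torsion sheaf $G$ maps to $j_{\dR*}j_\dR^*G$ with $t$-power torsion kernel and cokernel. By~(c) and d\'evissage, $H^i(\bbZ_p^\Nyg,G)=0$ for $i>2$. The Leray spectral sequence now gives a uniform bound on~$X^\Nyg$. The same bound holds on~$X^\Delta$, since $j_\dR$ is affine.

The cohomology of a coherent sheaf is the derived limit of the cohomology of its reductions modulo the powers of an ideal of definition. This costs one degree. Passing to the equalizer of Reminder~\ref{Rmd:gauges}\,(a) costs one more.
\end{proof}

\begin{KLem}\label{KLem:nil}
If a morphism $f$ of $\cK(X)$ vanishes in $\Perf(B)$ for every chart of our cover, then $f^{\otimes(c+1)}=0$.
\end{KLem}

\begin{proof}
By rigidity we may assume that $f\colon\unit\to F$. The composite $\unit\to\tau^{\ge0}F$ is the same thing as a map $\unit\to H^0(F)$ in the heart. It vanishes on the charts, so it is zero. Thus $f$ factors through $\tau^{\le-1}F$. Then $f^{\otimes(c+1)}$ factors through an object concentrated in degrees $\le-c-1$, and it vanishes by Lemma~\ref{Lem:cd}.
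\end{proof}

\section{Rank functions}\label{sec:ranks}

Fix a chart. We determine which rank functions of Remark~\ref{Rem:types} coincide. For $R=\cO_K$ the next statement is well known; see \cite[Prop.\,4.3]{BMS}.

\begin{Prop}\label{Prop:rational}
Every non-zero stable ideal $I\subseteq A$ contains a power of~$p$. Hence the rank functions $n_\fp$ with $p\notin\fp$ all coincide.
\end{Prop}

\begin{proof}
We start with a remark on a noetherian domain~$S$ of characteristic~$p$:
\begin{equation}\label{eq:idem}
\text{if }\varphi(J)S=J,\text{ then }J=0\text{ or }J=S.
\end{equation}
Indeed, such an ideal satisfies $J=J^2$.

Suppose first that $A=\widetilde R$ and $E=p$. Let $J=I[1/p]\cap A$. Since $\varphi$ is flat, $A/\varphi(J)A$ has no $p$-torsion, and therefore $\varphi(J)A=J$. By~\eqref{eq:idem}, the image of $J$ in $A/p$ is zero or everything. In the first case $J=pJ$, so $J=0$, which is excluded. In the second case $J=A$.

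Now consider the mixed case. Frobenius multiplies the $z$-adic order of an ideal by~$p$, and $E$ has order zero. So $I$ has order zero. Thus its image in $A/z=\widetilde R$ is non-zero, and stable for $E=p$. By the first case, $I$ contains an element $p^a+zy$.

Suppose that some prime contains $I$ but not~$p$. Let $\Sigma$ be the finite set of such primes of smallest height. As $\varphi$ is finite flat, $\fp\mapsto\varphi^{-1}(\fp)$ is surjective on $\Spec(A)$ and preserves heights. By stability,
\begin{equation}\label{eq:Sigma}
\fp\in\Sigma\iff\varphi^{-1}(\fp)\in\Sigma\qquad\text{whenever }E\notin\fp.
\end{equation}

If no member of $\Sigma$ contains~$E$, then $\varphi^{-1}$ has a periodic point $\fp\in\Sigma$. This prime contains $p^a+z^{p^n}\varphi^n(y)$ for infinitely many~$n$. As ideals of~$A$ are $z$-adically closed, we get $p\in\fp$, a contradiction.

So some $\fp_0\in\Sigma$ contains~$E$. Choose primes $\fp_n$ with $\varphi^{-1}(\fp_{n+1})=\fp_n$. Then $\fp_n$ contains $\varphi^n(E)$ but not~$p$. The $\varphi^n(E)$ are Eisenstein polynomials of different degrees, so they are pairwise coprime in $W[1/p][z]$. Hence the $\fp_n$ are distinct, and $E\notin\fp_n$ for $n\ge1$. By~\eqref{eq:Sigma} they all lie in the finite set~$\Sigma$, again a contradiction.

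The last assertion follows by applying the first to the jump ideals of~$N$.
\end{proof}

\begin{Lem}\label{Lem:etale}
In the mixed case, the rank functions $n_\fp$ with $p\in\fp$ and $z\notin\fp$ all coincide.
\end{Lem}

\begin{proof}
Apply~\eqref{eq:idem} to the jump ideals of~$N$ in the domain $(A/p)[1/z]=(A/p)[1/E]$.
\end{proof}

The Hodge ranks in characteristic zero are not controlled by Frobenius, as the object $\mathbb H$ of Construction~\ref{Cons:four} shows. Here we use the Galois action.

\begin{Prop}\label{Prop:Tate}
In the mixed case, $h_\fr=n_{(0)}$ for every $\fr\in\Spec(R[1/p])$.
\end{Prop}

\begin{proof}
Let $F\in\cK(X)$. Since $B$ is a domain, $h_\fr(F)\ge n_{(0)}(F)$, with strict inequality on a closed set. So we may assume that $\fr$ is maximal. It then comes from a point $\Spf(\cO_L)\to X$, with $L/K$ finite. Let $C$ be a completed algebraic closure of~$L$, and let $G$ be the absolute Galois group of~$L$. Pull $F$ back to~$\cO_C$, and let $M$ be the resulting complex over the Rees algebra of $\ker\theta$.

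Killing $t$ and inverting~$p$ in that Rees algebra gives the graded polynomial ring
\[
S=\bigoplus_{i\ge0}C(i).
\]
Put $Q=M\otimes S$. The graded $S$-module $H=H^*(Q)$ carries a semilinear $G$-action. Its generic rank is the dimension of $H^*(N\otimes_AC)$, which is $n_{(0)}(F)$ by Proposition~\ref{Prop:rational}. On the other hand $h_\fr(F)=\dim H^*(Q\otimes_SC)$. It therefore suffices to show that the torsion submodule $T\subseteq H$ vanishes.

Call a semilinear $C$-representation of~$G$ \emph{trivial} if it has a finite basis of invariants. Since $C^G=L$, trivial representations are stable under subquotients. By Reminder~\ref{Rmd:gauges}\,(d), the complex $Q\otimes_SC$ is defined over~$L$, so its cohomology is trivial. As $H/T$ is free, both $T/S_{>0}T$ and $\Tor_1^S(T,C)$ are subquotients of that cohomology. So they are trivial too.

Suppose that $T\ne0$, and let $T_j$ be its top graded piece. Then $T_j(1)\subseteq\Tor_1^S(T,C)$ is trivial. Let $i\le j$ be minimal with $S_{j-i}T_i\ne0$. Multiplication gives a non-zero equivariant map
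\[
(T/S_{>0}T)_i\,(j-i+1)\longrightarrow T_j(1).
\]
This yields a non-zero equivariant map $C(m)\to C$ with $m\ge1$, contradicting Tate's theorem \cite[\S3.3]{Tate}.
\end{proof}

\section{Spectrum of a smooth formal scheme}

For $x\in X_0$, let $\Hod_x$ and $\dR_x$ be the kernels of the Hodge and de Rham realizations at the perfection of~$\kappa(x)$. Let $\cris$ be the kernel of the crystalline realization at the generic point of~$X_0$. In the mixed case, choose an $\cO_C$-point lying in all charts of our cover, and let $\et_p$ be the kernel of the \'etale realization modulo~$p$ at that point.

\begin{Prop}\label{Prop:points}
On each chart, every rank function is that of one of the realizations just listed. Every prime of $\cK(X)$ is one of $\Hod_x$, $\dR_x$, $\et_p$ and~$\cris$.
\end{Prop}

\begin{proof}
We go through Remark~\ref{Rem:types}. If $p\notin\fp$ and $p\notin\fr$, then $n_\fp$ and $h_\fr$ equal the crystalline rank, by Propositions~\ref{Prop:rational} and~\ref{Prop:Tate}. If $p\in\fp$ and $E\notin\fp$, then $n_\fp$ is the \'etale rank, by Lemma~\ref{Lem:etale}. The remaining primes $\fp$ and $\fr$ are points of~$X_0$. They are fixed by~$\varphi^{-1}$, and they give the de Rham and Hodge ranks. Conclude by Key Lemma~\ref{KLem:nil} and Lemma~\ref{Lem:ranks}, applied to the product of the rings~$B$.
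\end{proof}

\begin{Cons}\label{Cons:supports}
Let $Z\subseteq X_0$ be a reduced closed subscheme. The Hodge--Tate divisor $X^\HT\subset X^\Delta$ maps to~$X$. Pulling $\cO_Z$ back to $X^\HT$ and pushing forward gives a coherent quotient $\mathcal Q_Z$ of~$\cO_{X^\Delta}$. On a chart it is $A/\fa$, where $\fa\supseteq(p,E)$ is the ideal of~$Z$. Let $\mathbb D_Z$ be the image of
\[
\cO_{X^\Nyg}\longrightarrow j_{\HT*}\mathcal Q_Z\oplus j_{\dR*}\mathcal Q_Z .
\]
This is a coherent sheaf. The two open immersions have disjoint images, so both restrictions of $\mathbb D_Z$ are canonically~$\mathcal Q_Z$. Thus $\mathbb D_Z\in\cK(X)$.

On a chart, $\mathbb D_Z$ is the image of $B$ in $(A/\fa)[u^{\pm1}]\times(A/\varphi(\fa)A)[t^{\pm1}]$. Its support there is the full preimage of~$Z$ in $\Spec(B)$. So its non-zero realizations are exactly the Hodge and de Rham ones at points of~$Z$.

For $Z=X_0$, consider also the images of $\cO_{X^\Nyg}$ in the two summands separately. On a chart, they are supported on the $u$-axis and on the $t$-axis over~$X_0$. Their derived tensor product $\mathbb H_X$ vanishes on both open substacks, so it is an $F$-gauge. Its non-zero realizations are exactly the Hodge ones at points of~$X_0$.
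\end{Cons}

\begin{Thm}\label{Thm:smooth}
The primes $\Hod_x$, $\dR_x$ $(x\in X_0)$, $\cris$ and, in the mixed case, $\et_p$ are pairwise distinct, and they make up $\Spc(\cK(X))$. The closed subsets are the whole space, the complement of~$\{\cris\}$, and the sets $Z'^{\,\Hod}\sqcup Z^\dR$ for closed $Z\subseteq Z'\subseteq X_0$.
\end{Thm}

\begin{proof}
Let $F\in\cK(X)$. On each chart, the support of $M_A(F)$ is closed in $\Spec(B)$. The ring $B$ is a domain, and so is $B/p$ in the mixed case. Hence, if $\cris\in\supp(F)$, then $\supp(F)$ is everything. If $\et_p\in\supp(F)$, then $\supp(F)$ contains all $\Hod_x$ and~$\dR_x$. In any case, the sets
\[
Z=\{x\mid\dR_x\in\supp(F)\}\qquad\text{and}\qquad Z'=\{x\mid\Hod_x\in\supp(F)\}
\]
are closed, and $Z\subseteq Z'$ by~\eqref{eq:axes}. By Proposition~\ref{Prop:points}, every support is therefore on our list.

Conversely, the sets on the list are the supports of $\unit$, of $\cone(p)$, and of
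\[
\mathbb D_Z\oplus(\mathbb D_{Z'}\otimes\mathbb H_X).
\]
These supports separate the primes of the statement. The list is stable under arbitrary intersections, so it contains all closed subsets.
\end{proof}

The spectrum is noetherian, so Corollary~\ref{Cor:ideals} follows from Reminder~\ref{Rmd:Spc}.

\section{Applications}

We have compared rank functions, and not merely their kernels. So we obtain a statement about morphisms as well.

\begin{Cor}[Nilpotence]
For $X$ as in Notation~\ref{Not:charts}, a morphism of $\cK(X)$ is $\otimes$-nilpotent if and only if all of the following realizations of it vanish:
\begin{enumerate}[\rm(a)]
\item the Hodge and de Rham realizations at every point of~$X_0$;
\item the crystalline realization at one point;
\item in the mixed case, the \'etale realization modulo~$p$ at one $\cO_C$-point.
\end{enumerate}
A morphism of $\cK(\Spf\cO_C)$ is $\otimes$-nilpotent if and only if its seven realizations in~\eqref{eq:seven} vanish.
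\end{Cor}

\begin{proof}
Combine Lemma~\ref{Lem:ranks} with Propositions~\ref{Prop:points} and~\ref{Prop:seven}. The choice of points in (b) and~(c) is immaterial, by Proposition~\ref{Prop:rational} and Lemma~\ref{Lem:etale}.
\end{proof}

\begin{Cor}
Let $X$ be as in Notation~\ref{Not:charts} and let $F\in\cK(X)$. Then $\ideal{F}=\cK(X)$ if and only if one crystalline realization of~$F$ is non-zero. Otherwise $F$ is killed by a power of~$p$.
\end{Cor}

\begin{proof}
By Theorem~\ref{Thm:smooth}, either $\supp(F)$ is everything or $F\in\ideal{\cone(p)}$.
\end{proof}

\begin{Rem}
The last corollary fails over~$\cO_C$, as $\Kos(\sigma)$ and $\mathbb H$ show. For an $\cO_C$-point of~$X$ with reduction $x\in X_0$, the induced map
\[
\Spc(\cK(\Spf\cO_C))\longrightarrow\Spc(\cK(X))
\]
sends $\et_p$, $\dR_p$ and $\Hod_p$ to $\et_p$, $\dR_x$ and~$\Hod_x$. It collapses the other four points of~\eqref{eq:seven} to the generic point, which is the only prime of~$\cK(X)$ containing $\cone(p)$.
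\end{Rem}

\begin{thebibliography}{BMS18}

\bibitem[Bal05]{Bal05}
Paul Balmer.
\newblock The spectrum of prime ideals in tensor triangulated categories.
\newblock {\em J. Reine Angew. Math.}, 588:149--168, 2005.

\bibitem[Bal10]{Bal10}
Paul Balmer.
\newblock Spectra, spectra, spectra -- tensor triangular spectra versus {Z}ariski spectra of endomorphism rings.
\newblock {\em Algebr. Geom. Topol.}, 10(3):1521--1563, 2010.

\bibitem[Bal18]{Bal18}
Paul Balmer.
\newblock On the surjectivity of the map of spectra associated to a tensor-triangulated functor.
\newblock {\em Bull. Lond. Math. Soc.}, 50(3):487--495, 2018.

\bibitem[BG25]{BG25}
Paul Balmer and Martin Gallauer.
\newblock The spectrum of {A}rtin motives.
\newblock {\em Trans. Amer. Math. Soc.}, 378:1733--1754, 2025.

\bibitem[Bha22]{Bha}
Bhargav Bhatt.
\newblock Prismatic {$F$}-gauges.
\newblock Lecture notes, Princeton University, 2022.
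\newblock \url{https://www.math.ias.edu/~bhatt/teaching/mat549f22/lectures.pdf}.

\bibitem[BL22]{BL}
Bhargav Bhatt and Jacob Lurie.
\newblock Absolute prismatic cohomology.
\newblock Preprint, arXiv:2201.06120, 2022.

\bibitem[BMS18]{BMS}
Bhargav Bhatt, Matthew Morrow, and Peter Scholze.
\newblock Integral {$p$}-adic {H}odge theory.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 128:219--397, 2018.

\bibitem[BW15]{BW}
Nero Budur and Botong Wang.
\newblock Cohomology jump loci of differential graded {L}ie algebras.
\newblock {\em Compos. Math.}, 151(8):1499--1528, 2015.

\bibitem[Dri24]{Dri}
Vladimir Drinfeld.
\newblock Prismatization.
\newblock {\em Selecta Math. (N.S.)}, 30, 2024.

\bibitem[FF18]{FF}
Laurent Fargues and Jean-Marc Fontaine.
\newblock Courbes et fibr\'es vectoriels en th\'eorie de {H}odge {$p$}-adique.
\newblock {\em Ast\'erisque}, 406, 2018.

\bibitem[FJ13]{FJ}
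Jean-Marc Fontaine and Uwe Jannsen.
\newblock Frobenius gauges and a new theory of {$p$}-torsion sheaves in characteristic~{$p$}.
\newblock Preprint, arXiv:1304.3740, 2013.

\bibitem[Gal18]{Gal18}
Martin Gallauer.
\newblock Tensor triangular geometry of filtered modules.
\newblock {\em Algebra Number Theory}, 12(8):1975--2003, 2018.

\bibitem[Gal19]{Gal19}
Martin Gallauer.
\newblock tt-geometry of {T}ate motives over algebraically closed fields.
\newblock {\em Compos. Math.}, 155(10):1888--1923, 2019.

\bibitem[GL23]{GL}
Haoyang Guo and Shizhang Li.
\newblock Frobenius height of prismatic cohomology with coefficients.
\newblock Preprint, arXiv:2309.06663, 2023.

\bibitem[GM24]{GM}
Zachary Gardner and Keerthi Madapusi.
\newblock An algebraicity conjecture of {D}rinfeld and the moduli of {$p$}-divisible groups.
\newblock Preprint, arXiv:2412.10226, 2024.

\bibitem[Hal16]{Hall}
Jack Hall.
\newblock The {B}almer spectrum of a tame stack.
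\newblock {\em Ann. K-Theory}, 1(3):259--274, 2016.

\bibitem[Lau23]{Lau}
Eike Lau.
\newblock The {B}almer spectrum of certain {D}eligne--{M}umford stacks.
\newblock {\em Compos. Math.}, 159(6):1314--1346, 2023.

\bibitem[Ma26]{Ma}
Chenglong Ma.
\newblock Invariant primes in {L}ubin--{T}ate space and {H}ovey--{S}trickland at every height.
\newblock Preprint, arXiv:2610.10072, 2026.

\bibitem[Pen25]{Pen}
Dylan Pentland.
\newblock Syntomification and crystalline local systems.
\newblock Preprint, 2025.

\bibitem[SS26]{SS}
Jean Paul Schemeil and Fraser Sparks.
\newblock Tate and {A}rtin--{T}ate motivic tensor-triangular geometry.
\newblock Preprint, arXiv:2610.40806, 2026.

\bibitem[Tat67]{Tate}
John Tate.
\newblock {$p$}-divisible groups.
\newblock In {\em Proc. Conf. Local Fields (Driebergen, 1966)}, pages 158--183. Springer, Berlin, 1967.

\bibitem[Tho97]{Tho}
Robert W. Thomason.
\newblock The classification of triangulated subcategories.
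\newblock {\em Compositio Math.}, 105(1):1--27, 1997.

\end{thebibliography}
\end{document}
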